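\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CBbb}{\mathbb C}
\newcommand{\NBbb}{\mathbb N}
\newcommand{\RBbb}{\mathbb R}
\newcommand{\ZBbb}{\mathbb Z}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Rcal}{\mathcal R}
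\newcommand{\Qscr}{\mathscr Q}
\newcommand{\Ibold}{{\bf I}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slope}{sl}

\allowdisplaybreaks

\begin{document}
\title[Min-max for the Yang-Mills functional]{Min-max theory for the Yang-Mills functional in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Yang-Mills functional, Morse theory, min-max, ideal connections, Hermitian-Yang-Mills connections}
\subjclass[2020]{53C07, 58E15, 58E05, 49Q20}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $m$ and $E\to M$ a $C^\infty$ hermitian vector bundle of rank $r\geq 2$. Atiyah and Bott \cite{AB} proposed to treat the Yang-Mills functional $\YM(A)=\int_M|F_A|^2$ as an equivariant Morse function on the affine space $\Acal(E)$ of unitary connections. The underlying principle is that the topology of the sublevel sets can change only at the energy of a critical point. For $m\leq 3$ this is justified by the convergence of the Yang-Mills flow \cite{Dask,Rade}. For $m=4$ energy can concentrate at points, and the Palais-Smale condition fails. Sedlacek \cite{Sed} and Taubes \cite{Taubes} showed that variational methods still apply if critical points are allowed to carry bubbles.

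For $m\geq 5$ the limits of \emph{exact solutions} are well understood. By work of Uhlenbeck, Nakajima \cite{Nak} and Tian \cite{Tian}, a sequence of Yang-Mills connections of bounded energy subconverges away from a closed rectifiable set of codimension $4$. Naber and Valtorta \cite{NV} proved that the density of the energy lost on this set is a finite sum of energies of Yang-Mills connections on $S^4$. On a K\"ahler manifold more can be said if one restricts to \emph{integrable} connections. The flow then exists for all time, and its limits are described by coherent sheaves \cite{DW,Jacob,Sibley}. In the projective case, Sibley and Wentworth \cite{SW} proved that the flow maps the semistable stratum continuously to the space of ideal Hermitian-Yang-Mills (HYM) connections of \cite{GSTW}, as Morse theory would predict.

These results do not give a variational theory on $\Acal(E)$ itself. There the flow can blow up in finite time \cite{Naito}. The connections produced by a min-max procedure satisfy no equation, so they have no monotonicity formula or $\varepsilon$-regularity at small scales. For minimization with boundary data, Petrache and Rivi\`ere \cite{PR} obtained solutions in dimension five by passing to a larger class of weak connections, for which the bundle is no longer fixed (see also \cite{CR}). We are not aware of an earlier min-max theorem for $\YM$ when $m\geq 5$.

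In this paper we prove such a theorem in all these dimensions. The critical points are \emph{ideal Yang-Mills connections} $(A,\Sigma,\theta)$, which have the structure just described for limits of exact solutions. Thus $\Sigma$ is a closed rectifiable set of finite $(m-4)$-dimensional measure, $A$ is a smooth Yang-Mills connection on a bundle over $M\setminus\Sigma$, and $\theta(x)$ is a finite sum of Yang-Mills energies on $S^4$. The total energy $\YM(A)+\int_\Sigma\theta\, d\Hcal^{m-4}$ is stationary under diffeomorphisms (see Definition \ref{def:ideal}).

Let $K\subset\RBbb^p$ be compact and $K_0\subset K$ closed, possibly empty. Let $\{E_t\}_{t\in K}$ be a family of hermitian bundles on $M$. By this we mean that locally in $t$ they are identified with a fixed bundle, and that two such identifications differ by a gauge transformation depending continuously on $t$. Connections and gauge transformations carry the smooth topology. Fix $\beta\in(0,\infty]$ and a continuous family $A_t\in\Acal(E_t)$ with $\YM(A_t)<\beta$. Let $\Pi$ be its homotopy class, for homotopies that are constant over $K_0$ and stay in $\{\YM<\beta\}$. The \emph{width} of $\Pi$ is
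$$W=\inf_{\{A_t\}\in\Pi}\ \max_{t\in K}\ \YM(A_t)\ .$$

\begin{theorem*}
Let $(M,g)$ be a closed Riemannian manifold of dimension $m\geq5$, and suppose that $W>\YM(A_t)$ for all $t\in K_0$. Then there is an ideal Yang-Mills connection $(A,\Sigma,\theta)$ on $M$ with
$$\YM(A)+\int_\Sigma\theta\,d\Hcal^{m-4}=W\ .$$
Moreover, there are families $\{A^i_t\}\in\Pi$ with $\max_t\YM(A^i_t)\to W$, and points $t_i\in K$, such that $A^i_{t_i}$ converges to $(A,\Sigma,\theta)$ in the sense of Section \ref{sec:limits}.
\end{theorem*}

If $W$ is less than a positive constant depending on $(M,g)$ and $r$, then $\Sigma$ is empty by \eqref{eqn:mono}, and $A$ is a smooth solution of energy $W$. In general we obtain the basic principle of Morse theory.

\begin{corollary}\label{cor:morse}
Let $m\geq 5$, and suppose that no ideal Yang-Mills connection of rank $r$ on $M$ has energy in $[\alpha,\beta)$. Then the inclusion $\{\YM<\alpha\}\subset\{\YM<\beta\}$ of subsets of $\Acal(E)$ is a weak homotopy equivalence. In particular, it induces an isomorphism in equivariant cohomology for the gauge group.
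\end{corollary}

At the lowest level on a K\"ahler manifold, the method produces sheaves and analytic cycles from connections that are not assumed integrable. For the proposal to construct cycles from connections on smooth bundles, see \cite{Ram}.

\begin{corollary}\label{cor:kahler}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq3$, and let $A_i\in\Acal(E)$ satisfy
$$\Vert F^{0,2}_{A_i}\Vert_{L^2}+\Vert\sqrt{-1}\Lambda F_{A_i}-\lambda\Ibold\Vert_{L^2}\longrightarrow0$$
for a constant $\lambda$. Then a subsequence converges to an ideal connection given by an admissible HYM connection on a polystable reflexive sheaf $\Ecal$ and an effective analytic cycle $\Ccal$ of codimension $2$. We have $\Sigma=|\Ccal|\cup\sing(\Ecal)$, and in rational cohomology $c_1(\Ecal)=c_1(E)$ and $\ch_2(\Ecal)=\ch_2(E)+[\Ccal]$. In particular, $\ch_2(E)$ is algebraic if $X$ is projective.
\end{corollary}

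The proof of the Main Theorem follows the plan of Almgren and Pitts for minimal submanifolds \cite{Pitts}, in the continuous form of \cite{CDL}. Section \ref{sec:limits} shows that a Palais-Smale sequence has a smooth weak limit off a set of codimension $4$, although energy may still be lost anywhere. Section \ref{sec:comparison} rules out the diffuse part of this loss for locally minimizing sequences. The comparison there is modelled on those of Luckhaus \cite{Luck} and White \cite{White} for maps, and its use on Lin's \cite{Lin2}. Approximation of connections cube by cube also appears in \cite{PR}. Section \ref{sec:blowup} proves a compactness theorem for ideal connections, using slicing ideas from \cite{Lin,Tian,Riv}. In Section \ref{sec:am} these results are transferred to min-max sequences. This works because, for $m\geq5$, a modification in a ball of radius $\rho$ can be reached by a path that raises the energy by only $O(\rho^{m-4})$. We do not prove a bound on the Morse index, and the theorem does not exclude that all the energy is carried by $\Sigma$.

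\section{Uhlenbeck limits of Palais-Smale sequences}\label{sec:limits}

Throughout, $q=m-4\geq1$ and $U\subset M$ is open. Bundles are hermitian of rank $r$, and connections are smooth and unitary. We use $|\xi|^2=\tr\xi^*\xi$, so an instanton of charge $k$ on $\RBbb^4$ has energy $8\pi^2|k|$. Positive constants are denoted by $C$ and $c$. In local estimates they depend on $m$ and $r$, and in global ones also on $(M,g)$ and a bound for the energy. To \emph{rescale} by $\rho$ at $x$ means to use normal coordinates for $\rho^{-2}g$ at $x$. This multiplies energies by $\rho^{-q}$. Set
$$S_A(v,w)=\langle\iota_vF_A,\iota_wF_A\rangle\ .$$
This symmetric tensor is nonnegative, with trace $2|F_A|^2$.

A connection over a cube $D\subset \RBbb^m$ of diameter $\rho$ has a unitary frame $e$ with
\begin{equation}\label{eqn:frame}
\int_D|\nabla e|^2\leq C\rho^2\int_D|F_A|^2\ .
\end{equation}
Indeed, the radial gauge at $x$ satisfies $|\nabla e|(y)\leq C\rho\int_0^1|F_A|(x+t(y-x))\,dt$. Square this and average over $x,y\in D$, integrating first in $y$ for $t\geq1/2$ and first in $x$ for $t\leq 1/2$.

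\begin{definition}\label{def:weak}
Let $A_i$ be connections of bounded energy on bundles $E_i\to U$, and $A$ a connection on $E\to U$. We say that $A_i$ \emph{converges weakly} to $A$, and write $A_i\wto A$, if there are locally uniformly bounded smooth bundle maps $u_i:E\to E_i$ with
$$u_i^*u_i\to\Ibold\ ,\qquad\nabla u_i\to0\qquad\text{in }L^2_{loc}(U)\ .$$
Here $\nabla$ is induced by $A$ and $A_i$.
\end{definition}

\begin{remark}
One cannot require the $u_i$ to be isomorphisms. Any bundle on $S^6$ has connections that are flat outside a ball of radius $\rho$ and have energy $O(\rho^2)$. These converge weakly on all of $S^6$ to the product connection.
\end{remark}

\begin{lemma}\label{lem:weak}
Let $A_i$ be connections of bounded energy on $U$.
\begin{enumerate}
\item Suppose $A_i\wto A$, and that $|F_{A_i}|^2\to\mu$ and $S_{A_i}\to S$ as measures. Then $u_i^*F_{A_i}u_i\wto F_A$ in $L^2_{loc}$. The measures $\nu=\mu-|F_A|^2$ and $S-S_A$ are nonnegative, and $|F_{A_i}-u_iF_Au_i^*|^2\to\nu$.
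\item Weak limits are unique up to gauge. If each point has a neighbourhood on which $A_i$ converges weakly, then a subsequence converges weakly on $U$.
\item If $A_i\wto A$, then on any $U'\Subset U$ the $u_i$ can be chosen with $\nabla^2u_i$ bounded in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $A=d+a$ in a local frame, and let $D$ be the covariant derivative of $A_i$, so that $Du_i-u_ia\to0$ in $L^2_{loc}$. Then
$$u_i^*F_{A_i}u_i=d(u_i^*Du_i)-(Du_i)^*\wedge Du_i\longrightarrow da+a\wedge a$$
as distributions. The other claims follow by expanding $|F_{A_i}-u_iF_Au_i^*|^2$ and its contractions with vector fields.

(2) Let $u_i$ and $u_i'$ be two such sequences on an open set. The maps $(u_i')^*u_i$ are locally bounded, and their covariant derivatives tend to $0$. By Rellich's theorem they subconverge to a parallel isometry $T$, and $u_i-u_i'T\to0$ in $L^2_{loc}$. This gives uniqueness. On a countable locally finite cover, the isometries $T$ form a cocycle and glue the local limits. The local maps $u_i$ are then patched with a partition of unity.

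(3) On a smooth domain between $U'$ and $U$, solve $\nabla^*\nabla v_i+v_i=u_i$ with $v_i=u_i$ on the boundary. The $v_i$ are bounded by the maximum principle. They minimize $\Vert\nabla v\Vert_{L^2}^2+\Vert v-u_i\Vert_{L^2}^2$, so this quantity tends to $0$, and we may replace $u_i$ by $v_i$. The $1$-form $\xi=\nabla v_i$ has $d^\nabla\xi=F_{A_i}v_i-v_iF_A$ and $\nabla^*\xi$ bounded in $L^2$. For a cutoff function $\chi$, the Weitzenb\"ock formula gives
$$\Vert\nabla(\chi^2\xi)\Vert_{L^2}^2\leq C+C\Vert\chi\xi\Vert_{L^4}^2\ .$$
Integrating $\chi^4|\xi|^2\langle\xi,\nabla v_i\rangle$ by parts and using the bound on $v_i$ gives $\Vert\chi\xi\Vert^4_{L^4}\leq C+C\Vert\nabla(\chi^2\xi)\Vert_{L^2}^2$. The two inequalities imply the claim.
\end{proof}

A \emph{stationary pair} on $U$ consists of a finite measure $\mu$ and a nonnegative symmetric tensor valued measure $S$ of trace $2\mu$, such that
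\begin{equation}\label{eqn:stationary}
\int\Div Y\,d\mu=2\int\langle\nabla Y,dS\rangle
\end{equation}
for all vector fields $Y$ compactly supported in $U$. A Yang-Mills connection gives the stationary pair $(|F_A|^2,S_A)$. Taking $Y$ radial, as in \cite{Price}, one finds that for small $\rho$
\begin{equation}\label{eqn:mono}
e^{C\rho^2}\rho^{-q}\mu(B_\rho(x))\quad\text{is nondecreasing in }\rho\ .
\end{equation}
In particular, $\mu$ has no atoms. Let $\Theta(x)$ be the limit of \eqref{eqn:mono} as $\rho\to0$. We fix a constant $\varepsilon_0(m,r)>0$, on which finitely many smallness conditions will be imposed, and call $\Sigma=\{\Theta\geq\varepsilon_0\}$ the \emph{blow-up set}. By \eqref{eqn:mono}:
\begin{equation}\label{eqn:open}
e^{C\rho^2}\rho^{-q}\mu(\overline B_\rho(x))\leq\varepsilon<\varepsilon_0\quad\Longrightarrow\quad\Sigma\cap B_{s}(x)=\emptyset\ \text{ for some }s=s(\rho,\varepsilon)>0\ .
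\end{equation}

\begin{lemma}\label{lem:rect}
The set $\Sigma$ is closed and $q$-rectifiable, with locally finite $\Hcal^q$ measure, and $\mu\res\Sigma=\theta\,\Hcal^q\res\Sigma$ with $\theta>0$. At $\Hcal^q$-almost every $x\in\Sigma$, the rescalings of $(\mu,S)$ converge to $(1,\frac12\Pi^\perp)\,\theta(x)\Hcal^q\res P$. Here $P=T_x\Sigma$, and $\Pi^\perp$ is the projection to $P^\perp$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is closed by \eqref{eqn:open}. On it the density exists and is locally bounded above and below. So $\mu\res\Sigma$ is locally comparable to $\Hcal^q\res\Sigma$, and it is rectifiable by Preiss's theorem \cite{Preiss}. At a typical point the rescalings converge to $(1,s)\,\theta(x)\Hcal^q\res P$ for a constant matrix $s\geq0$ of trace $2$. Then \eqref{eqn:stationary} says that $\Ibold-2s$ annihilates $P^\perp$, which forces $s=\frac12\Pi^\perp$.
\end{proof}

Let $\Qscr\subset[0,\infty)$ be the set of finite sums of energies of Yang-Mills connections on rank $r$ bundles over $S^4$. It contains $8\pi^2\NBbb$. By the energy gap and the energy identity in dimension four \cite{DK,Taubes,Riv}, $\Qscr$ is closed and has a least positive element.

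\begin{definition}\label{def:ideal}
An \emph{ideal Yang-Mills connection} on $U$ is a triple $(A,\Sigma,\theta)$ such that:
\begin{enumerate}
\item $\Sigma\subset U$ is closed and $q$-rectifiable, and $A$ is a smooth Yang-Mills connection on a bundle over $U\setminus\Sigma$;
\item $\theta:\Sigma\to\Qscr\setminus\{0\}$ is measurable, and $\mu=|F_A|^2+\theta\,\Hcal^q\res\Sigma$ is finite;
\item $\mu$ and $S=S_A+\frac12\Pi^\perp\theta\,\Hcal^q\res\Sigma$ form a stationary pair, that is,
$$\int\bigl(|F_A|^2\Div Y-2\langle S_A,\nabla Y\rangle\bigr)+\int_\Sigma\theta\,\Div_\Sigma Y\,d\Hcal^q=0$$
for all compactly supported $Y$;
\item $\Theta\geq\varepsilon_0$ at every point of $\Sigma$.
\end{enumerate}
Its \emph{energy} is $\mu(U)$. Connections $A_i$ \emph{converge} to it if $|F_{A_i}|^2\to\mu$ as measures and $A_i\wto A$ on $U\setminus\Sigma$.
\end{definition}

By Lemma \ref{lem:weak}(1), the curvatures then converge strongly in $L^2_{loc}(U\setminus\Sigma)$. Recall the $\varepsilon$-regularity theorem for smooth solutions (\cite{Nak}, \cite[Thm.\ 2.2.1]{Tian}). If $\varepsilon_0$ and $\rho$ are small, $A$ is Yang-Mills on $B_\rho(x)$, and $\rho^{-q}\int_{B_\rho(x)}|F_A|^2\leq\varepsilon_0$, then
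\begin{equation}\label{eqn:epsreg}
\sup_{B_{\rho/2}(x)}\rho^{4+2l}|\nabla^lF_A|^2\leq C_l\,\rho^{-q}\int_{B_\rho(x)}|F_A|^2\ ,\qquad l\geq0\ .
\end{equation}

We now define Palais-Smale sequences. Let $A$ be a connection on $M$. Let $b$ be a skew-hermitian $1$-form and $Y$ a vector field, both compactly supported in $U$, with
\begin{equation}\label{eqn:norm}
\Vert b\Vert_{L^\infty}+\Vert d_Ab\Vert_{L^2}+\Vert Y\Vert_{C^3}\leq1\ .
\end{equation}
Lift the flow $\phi_s$ of $Y$ to the bundle by parallel transport, and set $A_s=\phi_s^*(A+sb)$. The curvature of $A+sb$ is $F_A+s\,d_Ab+s^2b\wedge b$, and pulling back by $\phi_s$ amounts to changing the metric. Hence, for $0\leq s\leq1$,
\begin{equation}\label{eqn:taylor}
\begin{split}
\YM(A_s)&\leq\YM(A)+s\,\delta_A(b,Y)+Cs^2\ ,\\
\delta_A(b,Y)&=\int 2\langle F_A,d_Ab\rangle-|F_A|^2\Div Y+2\langle S_A,\nabla Y\rangle\ .
\end{split}
\end{equation}
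The \emph{slope} $\slope(A,U)$ is the supremum of $-\delta_A(b,Y)$ subject to \eqref{eqn:norm}. It is bounded in terms of the energy and is continuous in $A$. The same two observations give
\begin{equation}\label{eqn:slope}
\slope(A_s,M)\leq C(\slope(A,M)+s)\ .
\end{equation}
A sequence of bounded energy is \emph{Palais-Smale in $U$} if $\slope(A_i,U)\to0$. The bundle may depend on $i$.

\begin{proposition}\label{prop:PS}
Let $A_i$ be Palais-Smale in $U$. After passing to a subsequence, $(|F_{A_i}|^2,S_{A_i})$ converges to a stationary pair $(\mu,S)$ on $U$, and $A_i$ converges weakly on $U\setminus\Sigma$ to a smooth Yang-Mills connection $A$.
\end{proposition}

We call $(\mu,S,\Sigma,A)$ the \emph{limit} of the sequence, and $\nu=\mu-|F_A|^2$ its \emph{defect}. We say that the limit is \emph{ideal on} an open set $O\subset U$ if $\nu=0$ on $O\setminus\Sigma$ and $\theta\in\Qscr$ almost everywhere on $O\cap\Sigma$. By Lemmas \ref{lem:weak}(1) and \ref{lem:rect}, this means that $A_i$ converges on $O$ to an ideal Yang-Mills connection.

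The proof needs a way to smooth a connection at a given scale.

\begin{lemma}\label{lem:smooth}
Let $A$ be a connection on a bundle $E$ over the $Ch$-neighbourhood $N$ of a cube $Q\subset\RBbb^m$. Suppose that $\delta(x)^2=h^{-q}\int_{B_{Ch}(x)}|F_A|^2\leq c$ for all $x\in Q$. Then there are a connection $\widetilde A$ on a bundle $\widetilde E\to Q$ and a map $u:\widetilde E\to E$ with $|u|\leq C$ and
$$|F_{\widetilde A}(x)|\leq Ch^{-2}\delta(x)\ ,\qquad\int_Q h^{-2}|\nabla u|^2+h^{-4}|u^*u-\Ibold|^2\leq C\int_N|F_A|^2\ .$$
\end{lemma}

\begin{proof}
For $z\in h\ZBbb^m$ choose $\chi_z$ supported in $z+(-h,h)^m$, with $\sum\chi_z^2=1$ and $|\partial^l\chi_z|\leq C_lh^{-l}$. Choose frames $e_z$ on $z+[-5h,5h]^m$ as in \eqref{eqn:frame}. For adjacent or equal $z,z'$, let $c_{zz'}$ be the mean of $e_z^*e_{z'}$ over the intersection of the cubes of side $4h$ centred at $z$ and $z'$. Consider the hermitian block matrix $H=(\chi_z\chi_{z'}c_{zz'})$ acting on $\bigoplus_z\CBbb^r$.

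Fix a cell of the lattice, a vertex $o$ of it and a point $x$ in it, and write $\delta=\delta(x)$. By the Poincar\'e inequality, for each vertex $z$ of the cell there is $w_z\in U(r)$ such that $e_zw_z-e_o$ has root mean square at most $C\delta$ on $o+[-3h,3h]^m$. Hence $|c_{zz'}-w_zw_{z'}^*|\leq C\delta$. So on the cell, in the $C^2$ norm at scale $h$, $H$ is within $C\delta$ of the projection $\jmath_0\jmath_0^*$, where $\jmath_0=(\chi_zw_z)_z$. Note that $\jmath_0^*d\jmath_0=\sum\chi_zd\chi_z=0$.

Let $\widetilde E$ be the sum of the eigenspaces of $H$ with eigenvalue greater than $1/2$, with the induced connection $\widetilde A$. Projecting $\jmath_0$ to $\widetilde E$ and orthonormalizing gives a unitary frame $\jmath$ within $C\delta$ of $\jmath_0$ in the same norm. The connection form $\jmath^*d\jmath$ is then $O(\delta/h)$, and the curvature is $O(\delta/h^2)$.

Let $u$ be the restriction to $\widetilde E$ of the map $v:(\xi_z)\mapsto\sum\chi_ze_z\xi_z$. On the cell,
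$$v\jmath_0-e_o=\sum\chi_z^2(e_zw_z-e_o)\ ,\qquad\nabla(v\jmath_0)=\sum\chi_z^2(\nabla e_z)w_z+\sum d(\chi_z^2)(e_zw_z-e_o)\ .$$
These have root mean square $O(\delta)$ and $O(\delta/h)$, respectively. Replacing $\jmath_0$ by $\jmath$ adds terms of the same size. Now sum over the cells.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:PS}]
Stationarity is immediate from \eqref{eqn:taylor}. By Lemma \ref{lem:weak}(2) and a diagonal argument, it suffices to work near a point $x\notin\Sigma$. Rescale at $x$ so that $g$ is within $\tau$ of the euclidean metric, with $\tau$ as small as we wish. By \eqref{eqn:mono} we may assume that $\mu(B_s(y))\leq C\varepsilon_0s^q$ for all balls near the unit cube $Q$.

If $h_i\to0$ slowly enough, the same bound holds for $|F_{A_i}|^2$ on balls of radius at least $h_i$. Lemma \ref{lem:smooth} then gives connections $\widetilde A_i$ that satisfy it on all balls. We apply the gauge theorem of Meyer-Rivi\`ere \cite[Thm.\ I.3]{MR} and Tao-Tian \cite[Thm.\ 4.6]{TT}. It states that a smooth connection with this bound, for $\varepsilon_0$ small, has the form $d+a_i$ in some gauge, with
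\begin{equation}\label{eqn:morrey}
\textstyle\sum_j\partial_j(a_i)_j=0\ ,\qquad\displaystyle\int_{B_s(y)\cap Q}|\partial a_i|^2+|a_i|^4\leq C\varepsilon_0s^q\quad\text{for all }y,s\ .
\end{equation}
A subsequence converges in $L^2$ to a form $a$ satisfying \eqref{eqn:morrey}. The maps $u_i$ of Lemma \ref{lem:smooth} satisfy the conditions of Definition \ref{def:weak} for $A=d+a$, and the proof of Lemma \ref{lem:weak}(1) gives $u_i^*F_{A_i}u_i\wto F_A$.

For a smooth compactly supported skew-hermitian $1$-form $\varphi$, the form $b_i=u_i\varphi u_i^*$ is bounded, and $d_{A_i}b_i-u_i(d_A\varphi)u_i^*\to0$ in $L^2$. The Palais-Smale condition gives $\int\langle F_A,d_A\varphi\rangle=0$. Thus, schematically,
$$\Delta a=\partial(\kappa\cdot\partial a)+\partial(a\cdot a)+a\cdot F_A\ ,\qquad|\kappa|\leq C\tau\ ,$$
where $\Delta$ is the euclidean Laplacian.

It remains to see that $a$ is smooth in the interior (cf.\ \cite{MR,TT}). By \eqref{eqn:morrey} and the Fefferman-Phong inequality \cite{Feff},
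$$\int|a|^2|\varphi|^2\leq C\sqrt{\varepsilon_0}\int|\partial\varphi|^2$$
for compactly supported $\varphi\in L^2_1$. Set $\Psi(R)=\int_{B_R(y)}|\partial a|^2+R^{-2}|a|^2$. Taking $\varphi$ to be a cutoff of $a$ gives $\int_{B_{R/2}}|a|^4\leq C\sqrt{\varepsilon_0}\,\Psi(R)$. On $B_{R/2}$ write $a=a_0+a_1$, with $a_0$ harmonic and $a_1=0$ on the boundary. Testing the equation with $a_1$ gives $\int|\partial a_1|^2\leq C(\tau^2+\sqrt{\varepsilon_0})\Psi(R)$. Hence, for $\lambda<1/4$,
$$\Psi(\lambda R)\leq C\bigl(\lambda^{m-2}+\lambda^{-2}(\tau^2+\sqrt{\varepsilon_0})\bigr)\Psi(R)\ .$$
Choose $\lambda$, and then $\tau$ and $\varepsilon_0$, so that the factor is at most $\lambda^{m-5/2}$. Iterating gives $\Psi(s)\leq Cs^{m-5/2}$. The function $f=|a||\partial a|+|a|^2+|a|^3$ therefore satisfies $\int_{B_s}f\leq Cs^{m-3/2}$, so its Newtonian potential is locally bounded. The equation has the form $La=O(f)$, with $L$ a second order elliptic operator with smooth coefficients. It follows that $a$ is locally bounded, and then smooth by the usual bootstrap.
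\end{proof}

\section{The method of local comparison}\label{sec:comparison}

Call a sequence $A_i$ \emph{locally minimizing in $U$} if each point of $U$ lies in a ball $B$ such that
$$\sup\bigl\{\YM(A_i)-\YM(A')\ \big|\ A'-A_i\text{ is compactly supported in }B\bigr\}\longrightarrow0\ .$$
The goal of this section is the following.

\begin{proposition}\label{prop:min}
If a Palais-Smale sequence in $U$ is locally minimizing in $U$, then its limit is ideal on $U$, and $\theta\in8\pi^2\NBbb$ almost everywhere.
\end{proposition}

We work in rescaled coordinates and write $Q_s=[-s,s]^m$. Let $Q$ be a closed cube of side between $2$ and $4$, divided into cubes of side $h\leq1/2$. Let $\Kcal$ be the resulting complex and $\Lcal$ its boundary complex, with skeleta $\Kcal^l$ and $\Lcal^l$. An integral over an $l$-skeleton is the sum of the integrals over the $l$-cells. Put
$$R(f)=\sum_{l=3}^{m-1}h^{m-l}\int_{\Lcal^l}f\ ,\qquad\ch_2(A)=-\frac1{8\pi^2}\tr(F_A\wedge F_A)\ .$$

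Let $A$ and $B$ be connections on bundles $E$ and $E'$ near $Q$, and let $\gamma:E'\to E$ be an isometry defined near $\Kcal^3$. The obstruction to extending $\gamma|_{\Kcal^3}$ over the $4$-cells is a cocycle $o$ with values in $\pi_3(U(r))=\ZBbb$. By the Chern-Simons formula,
\begin{equation}\label{eqn:CS}
\Bigl|o(\sigma)-\int_\sigma\bigl(\ch_2(B)-\ch_2(A)\bigr)\Bigr|\leq C\int_{\partial\sigma}|\nabla\gamma|\bigl(|F_A|+|F_B|\bigr)+|\nabla\gamma|^3\ .
\end{equation}

\begin{lemma}\label{lem:compare}
Suppose that $o=0$. For every $\eta>0$ there is a connection $A'$ on $E$, equal to $A$ outside the $\eta$-neighbourhood of $Q$, such that
\begin{align*}
\YM(A')-\YM(A)\leq{}&\int_Q\bigl((1+Ch)|F_B|^2-|F_A|^2\bigr)+C\,R\bigl(|F_A|^2+|F_B|^2\bigr)\\
&+C\int_{\Lcal^3}\bigl(|\nabla\gamma|^2+|\nabla\gamma|^4\bigr)+\eta\ .
\end{align*}
\end{lemma}

\begin{proof}
Trivialize both bundles. Since $Q$ is contractible, the inclusion $\Kcal^3\subset\Kcal^4$ is null-homotopic. As $\gamma$ extends over $\Kcal^4$, it is null-homotopic on $\Kcal^3$. It therefore extends to a smooth isometry near $Q$, which we use to identify $E'$ with $E$. Then $b=B-A$ satisfies $|b|=|\nabla\gamma|$ on $\Kcal^3$.

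Let $I=[0,h]$, with coordinate $t=sh$. The connection $\mathbb A=A+sb$ on $Q\times I$ has curvature
$$\mathbb F=(1-s)F_A+sF_B-s(1-s)\,b\wedge b+h^{-1}dt\wedge b\ .$$
We define a Lipschitz self-map $\Psi$ of $\partial Q\times I$ that preserves each cell. It is the identity on $\partial Q\times\partial I$ and on $\Lcal^3\times I$. Let $\sigma$ be an $l$-cell of $\Lcal$ with $l\geq4$, and suppose $\Psi$ is defined on $\partial(\sigma\times I)$. Centre the cube $\sigma\times I$ at the origin, let $\Vert\cdot\Vert$ be the norm having it as unit ball, and set
$$\Psi(z)=\min\{1,\Vert z\Vert/\varsigma\}\,\Psi(z/\Vert z\Vert)\ .$$
Since $\int_0^1t^{l-4}dt\leq1$, the region $\Vert z\Vert\geq\varsigma$ contributes at most $Ch\int_{\partial(\sigma\times I)}|\Psi^*\mathbb F|^2$ to the integral of $|\Psi^*\mathbb F|^2$. The remaining region contributes $O(\varsigma^{l-3})$, which is as small as we wish. So, up to arbitrarily small errors, the numbers $e_l=\int_{\Lcal^l\times I}|\Psi^*\mathbb F|^2$ satisfy
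\begin{align*}
e_l&\leq Ch\Bigl(e_{l-1}+\int_{\Lcal^l}|F_A|^2+|F_B|^2\Bigr)\ ,\qquad l\geq4\ ,\\
e_3&\leq Ch\int_{\Lcal^3}|F_A|^2+|F_B|^2+|b|^4+h^{-2}|b|^2\ .
\end{align*}
Hence $e_{m-1}$ is bounded by the last three terms in the statement.

Let $Q'\subset Q$ be the concentric cube whose side is shorter by $2h$. Define a Lipschitz map $\Phi$ as follows. Outside $Q$ it is $z\mapsto(z,0)$. On $Q'$ it is the dilation onto $Q\times\{h\}$. On the collar $Q\setminus Q'$, identified with $\partial Q\times I$ along rays, it is $\Psi$. The energy of $\Phi^*\mathbb A$ is at most $(1+Ch)\int_Q|F_B|^2$ on $Q'$, and at most $Ce_{m-1}$ on the collar. Finally, mollify the difference between $\Phi$ and $z\mapsto(z,0)$. The resulting smooth maps converge to $\Phi$ uniformly and in $L^4_1$, so we may take for $A'$ the pullback of $\mathbb A$ by one of them.
\end{proof}

We shall translate the grid by a uniformly distributed vector $v\in[0,h/4]^m$. For an $l$-cell $\sigma$ and $f\geq0$,
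\begin{equation}\label{eqn:mean}
\text{the mean of }\int_{\sigma+v}f\ \text{ is at most }\ Ch^{l-m}\int_{\sigma+[0,h/4]^m}f\ .
\end{equation}
Fix $h$, and suppose that $A_i\wto B$ near all the translates of $\Kcal^3$. Choose $u_i$ as in Lemma \ref{lem:weak}(3). By \eqref{eqn:mean} and Markov's inequality, we may exclude for each $i$ a set of $v$ of any prescribed small probability so that the following holds on $\Kcal^3$: the quantities $\nabla^2u_i$ and $F_{A_i}$ are bounded in $L^2$, while $\nabla u_i$ and $u_i^*u_i-\Ibold$ tend to $0$ in $L^2$. In dimension three $L^2_1\subset L^6$ and $L^4_1\subset C^0$. So $\nabla u_i\to0$ in $L^4(\Kcal^3)$, and $u_i^*u_i\to\Ibold$ uniformly there. The isometries $\gamma_i=u_i(u_i^*u_i)^{-1/2}$ are then defined near $\Kcal^3$, and
\begin{equation}\label{eqn:good}
\int_{\Kcal^3}|\nabla\gamma_i|^4\to0\ ,\qquad\text{the right hand side of \eqref{eqn:CS} tends to }0\ .
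\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:min}]
\emph{Step 1: there is no defect on $U\setminus\Sigma$.} Suppose otherwise. At $\nu$-almost every $x\notin\Sigma$ we have $\liminf_{\rho\to0}\rho^{-m}\nu(B_\rho(x))>0$, and $\kappa=\lim_{\rho\to0}\mu(B_\rho(x))/\nu(B_\rho(x))$ exists and is finite. Fix such a point. The first property gives arbitrarily small $\rho$ with $\nu(B_{4\sqrt m\rho}(x))\leq C\nu(B_\rho(x))$. After rescaling by such a $\rho$,
$$\mu(Q_3)\leq C\kappa\,\nu(B_1)\ ,\qquad\mu(Q_3)\leq C\Theta(x)+o_\rho(1)\ .$$

Let $h=1/N$. Take $Q=v+Q_s$, where $s$ is uniformly distributed in $h\ZBbb\cap(1,2]$. The collars for different $s$ have bounded overlap. So by \eqref{eqn:mean}, for large $i$ we can choose $(s,v)$ so that \eqref{eqn:good} holds with $B=A$, and so that $f=|F_{A_i}|^2+|F_A|^2$ satisfies
$$R(f)\leq Ch\,\mu(Q_3)\ ,\qquad\int_{\Kcal^4}f\leq Ch^{-q}\mu(Q_3)\ .$$
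If $h^{-q}\mu(Q_3)\leq c$, then \eqref{eqn:CS} shows that $o=0$. Lemma \ref{lem:compare} then lowers the energy of $A_i$ by at least
$$\nu(B_1)-Ch\,\mu(Q_3)-o(1)\ .$$
This is at least $\nu(B_1)/2$ if $h\leq c/\kappa$, contradicting the hypothesis.

The two conditions on $h$ are compatible. If $\Theta(x)=0$, fix $h\leq c/\kappa$ and take $\rho$ small. If $\Theta(x)>0$, then $\kappa=1$, because $F_A$ is bounded near $x$. In that case $h$ may be fixed in terms of $m$ and $r$, and it suffices that $\varepsilon_0$ is small.

\smallskip
\emph{Step 2: the density is an integer multiple of $8\pi^2$.} Let $x\in\Sigma$ be a point as in Lemma \ref{lem:rect}, write $\theta=\theta(x)$, and suppose that $\delta=\dist(\theta,8\pi^2\ZBbb)>0$. Rescaling by factors tending to $0$ and taking a diagonal sequence, we obtain connections $A_j$ on $Q_3$ with the following properties. The metrics tend to the euclidean one; $|F_{A_j}|^2\to\theta\Hcal^q\res P$, where $P=\RBbb^q\times\{0\}$; and no compactly supported change lowers the energy by more than $o(1)$. By \eqref{eqn:frame} and Lemma \ref{lem:weak}(2), $A_j$ subconverges weakly off $P$ to a flat connection. This is the product connection, since $\RBbb^4\setminus\{0\}$ is simply connected.

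Take $Q=v+Q_1$ and $h=2/N$ with $N$ odd. Call a $4$-cell \emph{central} if it meets $P$; it is then perpendicular to $P$. All other $4$-cells, and all $3$-cells, are at distance at least $h/4$ from $P$. The mean over $v$ of the energy on a fixed central cell tends to $\theta$. So this energy is at most $\theta+\delta/2$ with probability bounded below in terms of $\theta$ and $\delta$. We may therefore choose $v$ so that, in addition:
\begin{itemize}
\item \eqref{eqn:good} holds for the product connection;
\item the energy on the noncentral $4$-cells tends to $0$;
\item $R(|F_{A_j}|^2)\leq C'h$, where $C'=C'(\theta,\delta)$ is independent of $h$.
\end{itemize}
By \eqref{eqn:CS}, the obstruction cocycle of the trivialization $\gamma_j$ vanishes on the noncentral cells. The cocycle condition then shows that it has one value $k$ on all central cells. Moreover $8\pi^2|k|\leq\theta+\delta/2+o(1)$, and hence $8\pi^2|k|\leq\theta-\delta$.

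By cutting off a concentrated instanton, we find a connection on $\RBbb^4$ of charge $k$ and energy at most $8\pi^2|k|+\delta/2$, equal to the product connection outside $B_{h/8}$. Let $B$ be its pullback to $Q$. For this $B$ and the same $\gamma_j$ we have $o=0$, and $R(|F_B|^2)\leq C'h$. Lemma \ref{lem:compare} lowers the energy by at least $2^q\delta/2-C'h-o(1)$. For small $h$ this is a contradiction.
\end{proof}

\section{Quantization on the blow-up set}\label{sec:blowup}

We next show that ideal connections form a closed class. For a sequence of smooth solutions, the statement about $\theta$ is the energy identity of \cite{NV}. The proof here is different, and it allows the terms of the sequence to have blow-up sets of their own.

\begin{proposition}\label{prop:compact}
Let $V_j=(A_j,\Sigma_j,\theta_j)$ be ideal Yang-Mills connections of bounded energy on $U$, or on open sets $U_j\subset U$ that eventually contain any given compact subset of $U$. After passing to a subsequence, there is an ideal Yang-Mills connection $V=(A,\Sigma,\theta)$ on $U$ such that $\mu_j\to\mu$, and $A_j\to A$ smoothly modulo gauge, locally on $U\setminus\Sigma$.

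If each $V_j$ is the limit of connections $A_{j,i}$ as $i\to\infty$, then $A_{j,i(j)}$ subconverges to $V$ whenever $i(j)$ grows fast enough.
\end{proposition}

The main step is the following. We use coordinates $(x,y)\in\RBbb^q\times\RBbb^4$, write $\partial_a=\partial/\partial x_a$, and let $P=\{y=0\}$.

\begin{lemma}\label{lem:quant}
Let $V_j$ be ideal Yang-Mills connections on $B_{10}\subset\RBbb^m$, for metrics converging smoothly to the euclidean one. Suppose that $\mu_j\to\theta\,\Hcal^q\res P$ for a constant $\theta$, and that $\pi_j=\sum_aS_j(\partial_a,\partial_a)\to0$. Then $\theta\in\Qscr$.
\end{lemma}

\begin{proof}
Let $\ell_j(z)$ be the largest $s\leq1$ such that $B_s(z)$ misses $\Sigma_j$ and $|F_{A_j}|\leq s^{-2}$ on $B_s(z)$. This function is $1$-Lipschitz. By \eqref{eqn:mono} and \eqref{eqn:epsreg}, there is $\varepsilon_1>0$ such that
\begin{equation}\label{eqn:ell}
s^{-q}\mu_j(B_s(z))\leq\varepsilon_1\quad\Longrightarrow\quad\ell_j(z)\geq s/5\qquad(s\leq1)\ .
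\end{equation}
Applying \eqref{eqn:epsreg} on balls of radius $c\ell_j$ gives $\ell_j^{2+l}|\nabla^lF_{A_j}|\leq C_l$. With Fubini's theorem, it also shows that $\ell_j^l\nabla^lF_{A_j}$ is bounded in $L^2_{loc}$.

\smallskip
\emph{Step 1: choice of a slice.} For almost every $x$, the slice $\{x\}\times B^4_1$ meets $\Sigma_j$ in a finite set, on which $\theta_j\in\Qscr\setminus\{0\}$. Let $F$ denote the curvature of the restriction of $A_j$ to the slice, let $\tau_j=d_{A_j}^*F$ for the euclidean metric of the slice, and set
$$\mathfrak m_{j,x}=|F|^2dy+\sum_{(x,y)\in\Sigma_j}\theta_j(x,y)\,\delta_y\ .$$

Fix a cutoff function $\zeta(y)$ supported in $B^4_1$ and equal to $1$ on $B_{1/2}^4$. Let $f_j$ be the projection of $\zeta\mu_j$ to $P$. By Cauchy-Schwarz, $S_j(\partial_a,\cdot)\to0$ in mass on compact sets. So \eqref{eqn:stationary} for $Y=\varphi(x)\zeta(y)\partial_a$ gives $\nabla f_j=\Div X_j+Y_j$ on $B_2^q$, where $X_j$ and $Y_j$ are measures whose masses tend to $0$. Allard's strong constancy lemma \cite[1.(4)]{Allard} states that nonnegative measures of bounded mass with this property differ from constants by $o(1)$ in total variation on $B_1^q$. The constants must tend to $\theta$.

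The Jacobian $J$ of the projection $T\Sigma_j\to P$ satisfies $1-J\leq C\sum_a|\Pi^\perp\partial_a|^2+o(1)$. So by the area formula, $f_j$ differs from $\mathfrak m_{j,x}(\zeta)\,dx$ by a measure whose mass is bounded by that of $C\pi_j+o(1)\mu_j$. Thus $\mathfrak m_{j,x}(\zeta)\to\theta$ in $L^1(B_1^q)$.

Next let $\phi=(\iota_{\partial_a}F_{A_j})_a$, which tends to $0$ in $L^2_{loc}$. Let $\chi$ be a cutoff function. Integrate by parts with the weight $\chi^2(\ell_j-\epsilon)_+^2$, and let $\epsilon\to0$. Taking norms over the support of $\chi$, we get
$$\int\chi^2\ell_j^2|\nabla\phi|^2\leq C\Vert\phi\Vert_{L^2}\bigl(\Vert\ell_j^2\nabla^2\phi\Vert_{L^2}+\Vert\ell_j\nabla\phi\Vert_{L^2}\bigr)\longrightarrow0\ .$$
The Yang-Mills equation gives $|\tau_j|\leq C|\nabla\phi|+o(1)(|F_{A_j}|+|\nabla F_{A_j}|)$. Hence $\ell_j\tau_j\to0$ in $L^2_{loc}$.

By Fubini's theorem and the weak $(1,1)$ maximal inequality, we can now choose $x_j\in B^q_1$ such that, with $\mathfrak m_j=\mathfrak m_{j,x_j}$,
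\begin{equation}\label{eqn:slice}
\mathfrak m_j(\zeta)\to\theta\ ,\qquad\int_{\{x_j\}\times B_1^4}\ell_j^2|\tau_j|^2\to0\ ,\qquad\sup_{s\leq1}s^{-q}\pi_j\bigl(B^q_s(x_j)\times B_2^4\bigr)\to0\ .
\end{equation}
We write $\ell_j(y)$ for $\ell_j(x_j,y)$. By \eqref{eqn:ell} and \eqref{eqn:epsreg}, $\mathfrak m_j\to0$ on compact sets not containing $0$.

\smallskip
\emph{Step 2: $\varepsilon$-regularity on the slice.} Let $\varepsilon_2$ be half the least positive element of $\Qscr$. We claim that, for some $c>0$ and all large $j$,
\begin{equation}\label{eqn:slicereg}
B_s(y)\subset B_1^4\ ,\quad\mathfrak m_j(B_s(y))\leq\varepsilon_2\quad\Longrightarrow\quad\ell_j(y)\geq cs\ .
\end{equation}
Otherwise there are such balls $B_{s_j}(y_j)$ with $\ell_j(y_j)/s_j\to0$. They contain no atoms, so $\ell_j>0$ on them. Let $y_j'$ maximize $(s_j/2-|y-y_j|)/\ell_j(y)$, and dilate by $1/\ell_j(y_j')$ about $(x_j,y_j')$. Then $\ell_j(0)=1$, and $\ell_j\geq1/2$ on balls exhausting the slice $\RBbb^4$.

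On a tube around the slice, the connections subconverge smoothly to a Yang-Mills connection. By \eqref{eqn:slice} its curvature is annihilated by the $\partial_a$, so it is pulled back from a Yang-Mills connection on $\RBbb^4$. The latter has energy at most $\varepsilon_2$, and is flat by the removable singularities theorem \cite{U2}. By \eqref{eqn:mono}, the dilated measures $\mu_j$ subconverge on $\RBbb^m$. The limit is invariant under translations along $P$, by \eqref{eqn:stationary} and \eqref{eqn:slice}. It vanishes on the tube, and hence everywhere. Now \eqref{eqn:ell} contradicts $\ell_j(0)=1$.

\smallskip
\emph{Step 3: necks.} Consider an annulus $a<|y|<b$ in the slice, with any centre, of $\mathfrak m_j$-measure at most $\varepsilon_3<\varepsilon_2$. For $2a\leq|y|\leq b/2$, \eqref{eqn:slicereg} gives $\ell_j\geq c|y|$. So $|\nabla F|\leq C|y|^{-3}$, and therefore $|y|^2|F|\leq C\varepsilon_3^{1/6}$.

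Pass to the conformal metric $|y|^{-2}dy^2$ of $\RBbb\times S^3$. This has scalar curvature $6$ and no Weyl curvature, so the Weitzenb\"ock formula for self-dual or anti-self-dual $2$-forms $\psi$ of compact support gives
$$\int|d_{A_j}\psi|^2+|d_{A_j}^*\psi|^2\geq\bigl(2-C\varepsilon_3^{1/6}\bigr)\int|\psi|^2\ .$$
Fix $\varepsilon_3$ so that the factor is at least $1$, and take for $\psi$ a cutoff of $F^\pm$. By the Bianchi identity, $d_{A_j}F^\pm$ and $d^*_{A_j}F^\pm$ are controlled by $\tau_j$. Returning to the euclidean metric, we obtain
\begin{equation}\label{eqn:neck}
\mathfrak m_j\bigl(4a\leq|y|\leq \tfrac b4\bigr)\leq C\int\ell_j^2|\tau_j|^2+C\,\mathfrak m_j\bigl(2a\leq|y|\leq4a\bigr)+C\,\mathfrak m_j\bigl(\tfrac b4\leq|y|\leq \tfrac b2\bigr)\ .
\end{equation}

\smallskip
\emph{Step 4: induction.} Call $\theta'$ a \emph{cluster value} if, along a subsequence, there are balls $B_{s_j}(y_j)\subset B_1^4$ of $\mathfrak m_j$-measure tending to $\theta'$, such that $\mathfrak m_j(B_{s_j}(y_j)\setminus B_{ts_j}(y_j))\to0$ for every $t\in(0,1)$. By Step 1, $\theta$ is a cluster value. We show by induction on $\lceil\theta'/\varepsilon_3\rceil$ that every cluster value lies in $\Qscr$. If $\theta'\leq\varepsilon_3$, then $\theta'=0$ by \eqref{eqn:slicereg}.

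Suppose $\theta'>\varepsilon_3$. Let $\lambda_j\geq0$ be the least radius of a closed ball that carries all but at most $\varepsilon_3$ of the mass of $\mathfrak m_j\res B_{s_j}(y_j)$. Then $\lambda_j=o(s_j)$, and the centre of this ball is within $o(s_j)$ of $y_j$. Take this centre as origin, so that \eqref{eqn:neck} applies to $\lambda_j<|y|<s_j/2$. If $\lambda_j=0$ along a subsequence, let $a\to0$ in \eqref{eqn:neck}. Then $\theta'$ is a limit of weights of atoms, and so lies in the closed set $\Qscr$.

If $\lambda_j>0$, dilate by $1/\lambda_j$. The measures subconverge to a measure $\mathfrak m$ on $\RBbb^4$. Its total mass is $\theta'$, by \eqref{eqn:neck} with $a=R\lambda_j$ and $R\to\infty$. Away from the finitely many atoms of mass at least $\varepsilon_2$, the connections subconverge smoothly modulo gauge, by \eqref{eqn:slicereg}. The limit is Yang-Mills by \eqref{eqn:slice}, and it extends to $S^4$ by \cite{U2}. So $\theta'$ is the sum of its energy and the masses of the atoms. Each of these masses is a cluster value, and is at most $\theta'-\varepsilon_3$ by the minimality of $\lambda_j$. This completes the induction.
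\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
The pairs $(\mu_j,S_j)$ subconverge to a stationary pair $(\mu,S)$. Let $\Sigma$ be its blow-up set. By \eqref{eqn:open} and \eqref{eqn:mono}, each $x\notin\Sigma$ is the centre of a ball that misses $\Sigma_j$ for large $j$, and on which \eqref{eqn:epsreg} applies. By Uhlenbeck's theorem \cite{U1}, the $A_j$ subconverge smoothly modulo gauge near $x$. The local limits glue to a Yang-Mills connection $A$, and $(\mu,S)=(|F_A|^2,S_A)$ off $\Sigma$. At a point of $\Sigma$ as in Lemma \ref{lem:rect}, a diagonal sequence of rescalings of the $V_j$ satisfies the hypotheses of Lemma \ref{lem:quant}. So $\theta\in\Qscr$ almost everywhere, and the limit is ideal.

For the last statement, compose the maps of Definition \ref{def:weak} with the local gauge transformations, on a countable cover of $U\setminus\Sigma$, and apply Lemma \ref{lem:weak}(2).
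\end{proof}

\section{Almost minimizing sequences}\label{sec:am}

A \emph{path supported in $U$} from $A$ is a continuous path $A+b_s$, $0\leq s\leq1$, with $b_0=0$ and all $b_s$ supported in one compact subset of $U$. Let $\Rcal_\delta(A,U)$ be the set of endpoints of such paths along which $\YM<\YM(A)+\delta$.

\begin{definition}
A sequence $A_i$ of bounded energy is \emph{almost minimizing in $U$} if there are $\delta_i>0$ such that
$$\YM(A_i)-\inf\bigl\{\YM(A')\mid A'\in\Rcal_{\delta_i}(A_i,U)\bigr\}\longrightarrow0\ .$$
\end{definition}

By \eqref{eqn:taylor}, from any $A$ there is a path supported in $U$ with
\begin{equation}\label{eqn:descent}
\YM(A+b_s)\leq\YM(A)\ ,\qquad\YM(A+b_1)\leq\YM(A)-c\,\slope(A,U)^2\ .
\end{equation}
So an almost minimizing sequence is Palais-Smale in $U$.

\begin{proposition}\label{prop:am}
The limit of a sequence that is almost minimizing in $U$ is ideal on $U$.
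\end{proposition}

Since $\delta_i$ may tend to $0$ arbitrarily fast, Proposition \ref{prop:min} does not apply directly. We use it through the next two lemmas.

\begin{lemma}\label{lem:cone}
Suppose that $A'-A$ is compactly supported in a small ball $B_\rho$. Then $A'\in\Rcal_\delta(A,B_{2\rho})$ for every $\delta>C\int_{B_{2\rho}}(|F_A|^2+|F_{A'}|^2)$.
\end{lemma}

\begin{proof}
Trivialize the bundle over $B_{2\rho}$. Choose smooth functions $\psi_s(t)$, continuous in $s\in(0,1]$, with $\psi_1(t)=t$ and
$$\psi_s(t)=t/s\ \text{ for }t\leq s\rho\ ,\qquad\psi_s(t)=t\ \text{ near }2\rho\ ,\qquad\psi_s\geq t\ ,\qquad\tfrac14\leq\psi_s'\leq\psi_s/t\ .$$
One may smooth, by convolution in $\log t$, the piecewise linear function with corners at $(5s\rho/4,5\rho/4)$ and $(7\rho/4,7\rho/4)$. The diffeomorphisms $\phi_s(x)=\psi_s(|x|)\,x/|x|$ satisfy
$$\frac{|D\phi_s|^4}{\det D\phi_s}\leq \frac{C\,(t/\psi_s)^{m-5}}{\psi_s'}\leq C\ ,$$
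because $m\geq5$. So pulling back by $\phi_s$ multiplies the energy in $B_{2\rho}$ by at most $C$. Follow $\phi_s^*A$ from $s=1$ down to a small value $s_0$, move linearly to $\phi_{s_0}^*A'$, and follow $\phi_s^*A'$ back to $s=1$. In the middle stage the connection changes only in $B_{s_0\rho}$, where its energy is $O(s_0^{q})$.
\end{proof}

\begin{lemma}\label{lem:replace}
Let $A_i$ be almost minimizing in $U$, with limiting energy measure $\mu$, and let $O\Subset U$ be open. Along a subsequence there are connections $A_i'$, equal to $A_i$ outside $O$ and Palais-Smale in $U$, whose limit is ideal on $O$ and satisfies $\mu'(\overline O)=\mu(\overline O)$.
\end{lemma}

\begin{proof}
Fix $i$, and let $A_{i,l}$, $l\to\infty$, be a minimizing sequence in $\Rcal_{\delta_i}(A_i,O)$ with $\YM(A_{i,l})\leq\YM(A_i)$. By \eqref{eqn:descent} it is Palais-Smale in $O$, and we pass to a convergent subsequence. The limiting measure has no atoms. So by Lemma \ref{lem:cone}, each point of $O$ lies in a ball such that, for large $l$, every change of $A_{i,l}$ supported in the ball that lowers the energy stays in $\Rcal_{\delta_i}(A_i,O)$. Hence the sequence is locally minimizing in $O$, and its limit is ideal on $O$ by Proposition \ref{prop:min}.

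By Proposition \ref{prop:compact}, a diagonal sequence $A_i'=A_{i,l(i)}$ subconverges on $O$ to an ideal connection. Both $A_i'$ and the endpoint of the path \eqref{eqn:descent} from $A_i'$ in $U$ lie in $\Rcal_{\delta_i}(A_i,U)$. Therefore $\YM(A_i)-\YM(A_i')\to0$ and $\slope(A_i',U)\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:am}]
Let $x\in U\setminus\Sigma$, and choose $\rho$ so that $\overline B_\rho(x)\subset U$ and the hypothesis of \eqref{eqn:open} holds. For small $s$, the ball $B_{3s}(x)$ misses the blow-up set of every stationary pair with the same mass on $\overline B_\rho(x)$. Apply Lemma \ref{lem:replace} to the annulus $O=B_{2s}(x)\setminus\overline B_s(x)$. The new weak limit $A'$ is a smooth Yang-Mills connection on $B_{3s}(x)$. So by Lemma \ref{lem:weak}(1), the defect $(\nu',S'-S_{A'})$ is itself a stationary pair there. It vanishes on $O$, so $\nu'(B_t(x))$ is constant for $s<t<2s$. As $q\geq1$ and $s$ is small, \eqref{eqn:mono} forces this constant to be $0$. But $A_i'=A_i$ on $B_s(x)$, and hence $\nu=0$ near $x$.

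Now let $x\in\Sigma$ be a point as in Lemma \ref{lem:rect}. For small $\rho$ apply Lemma \ref{lem:replace} to $O=B_{10\rho}(x)$, and rescale the resulting limit by $\rho$. Along a sequence $\rho\to0$, these converge to a pair $(\mu',S')$ on $\RBbb^m$ satisfying \eqref{eqn:stationary}. Outside $\overline B_{10}$ it equals
$$(\mu_0,S_0)=(1,\tfrac12\Pi^\perp)\,\theta(x)\Hcal^q\res P\ ,$$
and $\mu'(\overline B_{10})=\mu_0(\overline B_{10})$. The difference of the two pairs has compact support, so we may test \eqref{eqn:stationary} for it with linear vector fields. This gives $\int d(S'-S_0)=0$. Since $S'\geq0$, it follows that $S'(v,\cdot)=0$ for all $v\in P$. Then \eqref{eqn:stationary} shows that $\mu'$ is invariant under translations along $P$, so $\mu'=\mu_0$. The rescaled limits are ideal on $B_{10}$, and Lemma \ref{lem:quant} gives $\theta(x)\in\Qscr$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

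It remains to find a min-max sequence to which Proposition \ref{prop:am} applies. We write $\slope(A)$ for $\slope(A,M)$, and note that $W<\beta$.

\begin{lemma}\label{lem:tight}
There are families $\{A^i_t\}\in\Pi$ with $\max_t\YM(A_t^i)\to W$, such that every sequence $A^i_{t_i}$ with $\YM(A^i_{t_i})\to W$ is Palais-Smale in $M$. The same holds for subsequences.
\end{lemma}

\begin{proof}
Choose $\varkappa>0$ with $\YM(A_t)<W-2\varkappa$ on $K_0$. For small $\eta>0$, take $\{A_t\}\in\Pi$ with $\max_t\YM(A_t)\leq W+\eta$. The condition \eqref{eqn:norm} is convex and $\delta_A$ is linear. So a partition of unity on $K$ gives continuous $(b_t,Y_t)$ satisfying \eqref{eqn:norm} and
$$\delta_{A_t}(b_t,Y_t)\leq-\slope(A_t)+\eta\ .$$
Let $\zeta:K\to[0,1]$ be continuous, equal to $0$ where $\YM(A_t)\leq W-2\varkappa$ and to $1$ where $\YM(A_t)\geq W-\varkappa$. Deform $A_t$ as in \eqref{eqn:taylor} for the time $s_t=c\,\zeta(t)\slope(A_t)$, where $c$ is small. The result $A_t'$ satisfies
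$$\YM(A_t')\leq\YM(A_t)-\tfrac c2\,\zeta(t)\slope(A_t)^2+C\eta\ .$$
Along the deformation the energy stays below $W+C\eta$, so $\{A_t'\}\in\Pi$. Now let $\eta\to0$. If $\YM(A'_t)\to W$ along a sequence, then $\YM(A_t)\to W$ and $\zeta(t)=1$ eventually. Hence $\slope(A_t)\to0$, and $\slope(A_t')\to0$ by \eqref{eqn:slope}.
\end{proof}

For small $\rho$, cover $M$ by finitely many balls of radius $\rho$, each meeting at most $L_0$ of them, with $L_0$ independent of $\rho$. Set $D=3^p$ and $L=DL_0$.

\begin{lemma}\label{lem:comb}
There is a subsequence of the families in Lemma \ref{lem:tight}, and points $t_i$ with $\YM(A^i_{t_i})\to W$, such that $A^i_{t_i}$ is almost minimizing in all but at most $L$ balls of the cover.
\end{lemma}

\begin{proof}
Choose $\delta_i\to0$ with $\max_t\YM(A^i_t)<W+\delta_i$. Fix a large $i$ and drop it from the notation. Say that $A$ is \emph{reducible} in $U$ if $\Rcal_\delta(A,U)$ contains a connection of energy less than $\YM(A)-(D+2)\delta$. The path that shows this for $A$ also works for all nearby connections. Let
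$$K'=\{t\in K\mid\YM(A_t)\geq W-(D+1)\delta\}\ ,$$
a compact set disjoint from $K_0$. We claim that for some $t\in K'$ the connection $A_t$ is reducible in at most $L$ of the balls. Passing to a subsequence along which these balls do not change then proves the lemma.

Suppose not. Divide $\RBbb^p$ into small closed cubes $\sigma$, and let $\sigma^+$ be the concentric open cube enlarged by the factor $3/2$. If the cubes are small enough, the following holds for each $\sigma$ meeting $K'$. The set $\sigma^+$ misses $K_0$; the bundles $E_t$ are identified over $\sigma^+\cap K$; and in each of more than $L$ balls there is one path $b_s$ showing that every $A_t$, $t\in\sigma^+\cap K$, is reducible there.

A cube is adjacent to fewer than $D$ others. So we can choose for each $\sigma$ in turn one of its balls, with its path $b_s^\sigma$, in such a way that adjacent cubes receive disjoint balls. Let $\zeta_\sigma:\RBbb^p\to[0,1]$ be continuous, supported in $\sigma^+$ and equal to $1$ on $\sigma$. Set
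$$A'_t=A_t+\sum_\sigma b^\sigma_{\zeta_\sigma(t)}\ .$$
For each $t$ at most $D$ terms are nonzero. They have disjoint supports, so their effects on the energy add. If $t\in K'$, some $\zeta_\sigma(t)$ equals $1$, and
$$\YM(A_t')<W+\delta+(D-1)\delta-(D+2)\delta<W\ .$$
If $t\notin K'$, then $\YM(A_t')<W-(D+1)\delta+D\delta<W$. Multiplying all the $\zeta_\sigma$ by a parameter in $[0,1]$ gives a homotopy along which the energy is less than $W+(D+1)\delta<\beta$. So $\{A_t'\}\in\Pi$, which contradicts the definition of $W$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Apply Lemma \ref{lem:comb} for radii $\rho_j\to0$. For each $j$ we get a sequence $A_{j,i}$ of members of the families of Lemma \ref{lem:tight}, with energy tending to $W$. It is Palais-Smale in $M$. By Proposition \ref{prop:am}, its limit is ideal outside at most $L$ closed balls of radius $\rho_j$. After passing to a subsequence, the centres of these balls converge to the points of a finite set $Z$.

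By Proposition \ref{prop:compact}, a diagonal sequence $A_{j,i(j)}$ subconverges on $M\setminus Z$ to an ideal connection. We may choose it to have energy tending to $W$, and to come from families of index tending to infinity. It is then Palais-Smale in $M$, so by Proposition \ref{prop:PS} it has a limit $(\mu,S,\Sigma,A)$ on all of $M$, with $\mu(M)=W$. This limit is ideal on $M\setminus Z$, and $\mu(Z)=0$ by \eqref{eqn:mono}. Hence it is ideal on $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:morse}]
Let $p\geq0$. Take a map of the disc $K=D^p$ into $\{\YM<\beta\}$ that sends $K_0=\partial D^p$ into $\{\YM<\alpha\}$. Its homotopy class has width $W<\beta$. If $W\geq\alpha$, the Main Theorem gives an ideal connection with energy in $[\alpha,\beta)$. So $W<\alpha$, and the map is homotopic relative to $K_0$ to a map into $\{\YM<\alpha\}$. Thus the inclusion is a weak equivalence. It is equivariant, so it induces a weak equivalence of Borel constructions.
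\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kahler}]
Let $\Omega=\omega^{n-2}/(n-2)!$. Every unitary connection satisfies
\begin{equation}\label{eqn:CW}
|F_A|^2\,dvol=-8\pi^2\,\ch_2(A)\wedge\Omega+\bigl(4|F_A^{0,2}|^2+|\Lambda F_A|^2\bigr)\,dvol\ .
\end{equation}
The integrals of $\ch_2(A)\wedge\Omega$ and $\tr\Lambda F_A$ are topological, so $A_i$ is a minimizing sequence for $\YM$. It is therefore Palais-Smale and locally minimizing. By Proposition \ref{prop:min} it subconverges to an ideal connection $(A,\Sigma,\theta)$ with $\theta\in8\pi^2\NBbb$. By Lemma \ref{lem:weak}(1), $A$ is integrable and HYM.

We now use the theorem of Bando and Siu \cite[Thms.\ 2 and 3]{BS}. An integrable HYM connection of finite energy, defined off a closed set of finite $\Hcal^{2n-4}$ measure, extends to a polystable reflexive sheaf $\Ecal$, and the connection is smooth wherever $\Ecal$ is locally free. The set $\sing(\Ecal)$ has real codimension at least $6$. So the support theorem for flat chains \cite[4.1.20]{Fed} shows that $\tr F_A$ and $\ch_2(A)$ are closed currents on $X$. Restricting to the complement of $\sing(\Ecal)$, we see that they represent the corresponding classes of $\Ecal$. Since $\tr F_{A_i}\wto\tr F_A$ in $L^2$, the first Chern classes agree.

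The curvatures converge strongly off $\Sigma$. So along a subsequence $\ch_2(A_i)\to\ch_2(A)-T$, where $T$ is a closed current carried by $\Sigma$ with $|T|\leq C\mu$. At almost every $x\in\Sigma$ the blow-up of $T$ is closed, has constant coefficients and is carried by $T_x\Sigma$. It is therefore a real multiple $k(x)$ of integration over that plane. Since $8\pi^2|\ch_2(A_i)|\leq|F_{A_i}|^2$ on every $4$-plane, we have $8\pi^2|k|\leq\theta$. On the other hand, \eqref{eqn:CW} gives $8\pi^2\,T\wedge\Omega=\theta\,\Hcal^{q}\res\Sigma$. By Wirtinger's inequality, $T_x\Sigma$ is complex and $k=\theta/8\pi^2\in\NBbb$.

Thus $T$ is a closed positive integral current. By King's theorem \cite{King} it is an effective analytic cycle $\Ccal$, and passing to cohomology gives $\ch_2(\Ecal)=\ch_2(E)+[\Ccal]$. Both $|\Ccal|$ and $\sing(\Ecal)$ lie in $\Sigma$. Off their union $\mu$ has a smooth density, so $\Theta=0$ there. Hence $\Sigma=|\Ccal|\cup\sing(\Ecal)$. Finally, on a projective manifold the Chern classes of coherent sheaves are algebraic.
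\end{proof}

\end{document}
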